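# Tangential chains and hitting sets for affine orbits of read-once branching programs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider black-box identity testing for polynomials that are computed by a read-once oblivious algebraic branching program after an unknown invertible affine change of variables. For $n$ variables, individual degree $d$ and width $w$, we construct an explicit hitting set of size $(nd+1)^{O(\log^8(2ndw))}$ over every field. Earlier constructions are exponential in the width. The proof follows one chain of directional derivatives and rests on a new exchange theorem for its directions. It also gives hitting sets for the orbit of iterated matrix multiplication and a width lower bound that holds in every coordinate system. A second chain argument handles the orbit of the determinant in characteristic zero.

**Keywords:** polynomial identity testing, hitting sets, algebraic branching programs, affine orbits, tangential interpolation

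**Novelty statement.** To our knowledge, these are the first quasi-polynomial hitting sets for orbits of read-once oblivious branching programs of polynomial width. They require no assumption on the reading order, the degree or the characteristic.

## 1 Introduction

Weighted automata, tensor trains and the kernels of bilinear systems all lead to polynomials of the form

$$P(y)=u^{\mathsf T}M_1(y_{\pi(1)})\cdots M_n(y_{\pi(n)})\,v, \tag{1}$$

where $u,v\in\mathbb F^w$, $\pi$ is a permutation, and the $M_i$ are $w\times w$ matrices of univariate polynomials. The representation (1) is a *read-once oblivious algebraic branching program* (ROABP) of width $w$. Throughout, $d\ge1$ bounds the degree of $P$ in each variable.

A *hitting set* for a class of polynomials is a set of points on which no nonzero member vanishes identically. For ROABPs, explicit hitting sets of quasi-polynomial size were obtained for known order in [9] and for unknown order in [8, 1], with improvements in [11]. These constructions depend on knowing the coordinates $y_i$.

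If the coordinates are unknown, one has to hit the *orbits*, which consist of the polynomials

$$f(x)=P(Ax+b),\qquad A\in\mathrm{GL}_n(\mathbb F),\quad b\in\mathbb F^n. \tag{2}$$

Allowing singular $A$ would give all algebraic branching programs, so (2) describes a dense subclass of them. Hitting sets for orbits were first studied by Medini and Shpilka [13] and by Saha and Thankey [16]. The latter obtained size $(nw)^{O(w^6\log n)}$ for multilinear $P$. The best bound known to us is due to Bhargava and Ghosh [5]:

$$(ndw)^{O(w^2\log n\,\cdot\,\min\{w^2,\ d\log w\})},$$

in characteristic zero or greater than $d$. It is quasi-polynomial only for polylogarithmic width. Hitting sets and lower bounds for orbits of general ROABPs were left open in [16], as were hitting sets for the orbits of iterated matrix multiplication and of the determinant.

Recent work gives polynomial-size hitting sets for polynomials with few independent partial derivatives [4], and matrix hitting points for noncommutative programs [4, 15]. Neither covers (2). The width-one polynomial $y_1\cdots y_n$ already has $2^n$ independent derivatives, and (2) is a commutative polynomial that is accessible only through scalar evaluations.

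In this paper, we answer the above questions from [16], the one on the determinant in characteristic zero. The main result is that every nonzero polynomial (2) stays nonzero under the substitution

$$x_i=\sum_{a=1}^{L}t_a z_a^{\,i-1},\qquad i=1,\dots,n,\qquad L=O(\log^8(2ndw)). \tag{3}$$

The proof resembles the tangential interpolation framework of Benner, Gugercin and Werner [3]. They replace exponentially many matrix products by one chain of scaled sums, with a separate scaling vector at each level. We apply a similar chain to the operators $\partial/\partial y_i$.

Several ingredients have earlier sources. The map (3) is a variant of the Shpilka–Volkovich generator [17], whose relation to directional derivatives is used in [13]. Alternately merging intervals and compressing them is the strategy of [9, 8, 1]. The new ingredient is Theorem 1. Its use of the symmetry between general directions was suggested by the proof of Green's hyperplane restriction theorem [10].

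Section 2 collects the preliminaries. Section 3 develops the framework and proves the main result. Section 4 treats three examples, and Section 5 concludes.

## 2 Mathematical preliminaries

This section introduces the two spaces attached to a set of variables and fixes the parameters.

### 2.1 Coefficient spaces of branching programs

We absorb $b$ into the matrices $M_i$ and $\pi$ into $A$. Thus $b=0$ and $\pi$ is the identity.

Let $K\supseteq\mathbb F$ be a field, $Q\in K[y]$ and $I\subseteq[n]$. The *coefficient space* $U_I(Q)\subseteq K[y_I]$ is the span of the coefficients of $Q$, viewed as a polynomial in the variables outside $I$. It is the smallest subspace with $Q\in U_I(Q)\otimes K[y_{I^c}]$. Its dimension is the rank of the coefficient matrix of $Q$ for the partition $(I,I^c)$; see [14].

If $I$ is an interval, then $U_I(P)$ lies in the span of the entries of $\prod_{i\in I}M_i(y_i)$. Hence

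$$\dim U_I(P)\le W:=w^2. \tag{4}$$

For disjoint sets $I,I'$, we have $U_{I\cup I'}(Q)\subseteq U_I(Q)\otimes U_{I'}(Q)$.

### 2.2 Directional derivatives

Let $\mathcal P_K$ be the space of polynomials over $K$ of degree at most $d$ in each $y_i$. For $q\in K^n$, the Hasse derivatives along $q$ are defined by

$$Q(y+tq)=\sum_{e\ge0}t^e\,(\partial_q^{(e)}Q)(y).$$

They generate a commutative algebra $S_K$ of operators on $\mathcal P_K$. Every translation is a composition of translations along the vectors of a basis. Therefore, the Hasse derivatives along any one basis generate $S_K$. The standard basis shows that $nd$ generators suffice.

The *derivative closure* of a coefficient space is the module

$$\mathcal D_I(Q)=S_K\,U_I(Q).$$

For disjoint $I,I'$, the space $\mathcal D_I(Q)\otimes\mathcal D_{I'}(Q)$ is closed under derivatives and contains $U_{I\cup I'}(Q)$. Thus

$$\dim\mathcal D_{I\cup I'}(Q)\le\dim\mathcal D_I(Q)\cdot\dim\mathcal D_{I'}(Q). \tag{5}$$

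### 2.3 Notation

Subspaces and ideals keep their names when scalars are extended. Such extensions preserve dimensions and commute with intersections and with products of ideals. For an ideal $\mathfrak a$ and a module $\mathcal D$, we write

$$\mathcal D[\mathfrak a]=\{N\in\mathcal D:\ \mathfrak aN=0\}.$$

The parameters are

$$\ell=\lceil\log_2(2ndw)\rceil,\quad g=30\ell,\quad h=32\ell^2,\quad E=(2n)^g,\quad \Delta=2^{2h^2}.$$

Since $E\le2^{30\ell^2}$ and $\ell\le2^{\ell-1}$, they satisfy

$$WE<2^h,\qquad 2ndE\le2^h,\qquad 5h^3W^2<2^{12+10\ell}<2^g. \tag{6}$$

## 3 Tangential framework for affine orbits

We first define the chain and then prove the exchange theorem. That theorem compresses the derivative closures, which yields the hitting set.

### 3.1 Bilinear system interpretation of identity testing

The transfer functions of a bilinear system have one block for each word in its matrices $N_1,\dots,N_n$. In [3], these words are replaced by a single chain of scaled sums $\sum_iq_iN_i$.

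A polynomial $P$ defines such a system. The state space is $\mathcal P_{\mathbb F}$, the input vector is $P$, the output is evaluation at $0$, and $N_i=\partial/\partial y_i$. The blocks are the mixed derivatives of $P$ at $0$, and the scaled sums are directional derivatives. We differentiate along each direction as often as possible and then pass to a new one.

Precisely, let

$$q(z)=A\,(1,z,\dots,z^{n-1})^{\mathsf T},\qquad K_a=\mathbb F(z_1,\dots,z_a),$$

where the $z_a$ are independent indeterminates. Any $n$ of the vectors $q(z_a)$ form a basis. Starting from $P_0=P\ne0$, define

$$P_a=\text{the leading coefficient, with respect to }t,\text{ of }P_{a-1}(y+t\,q(z_a)). \tag{7}$$

Each $P_a\in\mathcal P_{K_a}$ is nonzero. Moreover, $P_L(0)$ is the coefficient of a monomial in $t_1,\dots,t_L$ in $P(\sum_at_aq(z_a))$, and this polynomial is $f$ after the substitution (3). It therefore suffices to solve the following problem.

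**Problem 1 (Length of the tangential chain).** Find a small $L$, depending only on $n,d,w$, such that $P_L$ is constant in $y$.

**Lemma 1 (Properties of the chain).** For $I\subseteq[n]$ and $a\ge1$, the following statements hold:

(a) $\dim U_I(P_a)\le\dim U_I(P_{a-1})$.

(b) $\mathcal D_I(P_a)\subseteq\mathcal D_I(P_{a-1})$.

(c) For $c\le a$, the polynomial $P_a$ is invariant under translations along $q(z_c)$, and $U_I(P_a)$ is closed under all Hasse derivatives along $q(z_c)$.

*Proof.* (a) A translation acts separately on $y_I$ and $y_{I^c}$, so it preserves the rank of the coefficient matrix. The leading coefficient of a matrix polynomial has no larger rank than the matrix polynomial, as one sees from the leading terms of the minors. A related observation appears in [6].

(b) The polynomial $P_a$ is a Hasse derivative of $P_{a-1}$. Hence it lies in $\mathcal D_I(P_{a-1})\otimes K_a[y_{I^c}]$.

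(c) Replacing $t$ by $t+t'$ in (7) does not change the leading coefficient in $t$. This gives invariance along $q(z_a)$. Earlier invariances persist because translations commute. For any of these directions $q$,

$$P_a(y_I+tq_I,\ y_{I^c})=P_a(y_I,\ y_{I^c}-tq_{I^c})\in U_I(P_a)\otimes K_a[y_{I^c},t].$$

Comparing coefficients in $y_{I^c}$ and $t$ proves the last claim. ∎

Thus $U_I(P_a)$ stays small and is closed under the directions already used. This alone does not bound its derivative closure, since the space depends on those directions. The next subsection transfers the information to independent directions.

### 3.2 Exchange of tangential directions

Let $\zeta$ be a tuple of $g$ independent indeterminates over $K$. Denote by $\mathcal A_K(\zeta)$ the $K(\zeta)$-subalgebra of $S_{K(\zeta)}$ generated by the Hasse derivatives along the vectors $q(z)$, $z\in\zeta$.

We call an ideal $\mathfrak n\subseteq S_K$ *$C$-thin* if $\mathfrak n\cap\mathcal A_K(\zeta)$ has codimension at most $C$ in $\mathcal A_K(\zeta)$. This property is preserved when $K$ is extended. The unit ideal is $0$-thin.

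The first half of the next lemma is the familiar counting of monomials with few divisors; compare [8, 7].

**Lemma 2 (Codimension of thin ideals).** If $\mathfrak n\subseteq S_K$ is $C$-thin and $C<2^g$, then

$$\dim S_K/\mathfrak n\le E\qquad\text{and}\qquad\dim S_K/\mathfrak n^m\le(2ndE)^m\quad\text{for }m\ge1.$$

*Proof.* We may assume that $\mathfrak n$ is proper. Adjoin $n$ new indeterminates $s_1,\dots,s_n$, and use the Hasse derivatives along the basis $q(s_1),\dots,q(s_n)$ as generators. Fix a monomial order in these generators. The standard monomials form a basis of the quotient by $\mathfrak n$, and every divisor of a standard monomial is standard.

Suppose that a standard monomial involves $g$ different directions. Choose one of its generators for each of them. The $2^g$ square-free products of the chosen generators are standard, and so they are independent modulo $\mathfrak n$. This contradicts thinness.

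Thus the quotient is spanned by the subalgebras belonging to sets of $\min\{g,n\}$ directions. There are at most $n^g$ such sets, and each contributes dimension at most $C$. This proves the first bound.

For the second bound, work over $K$ with the $nd$ coordinate generators. Choose representatives $b_1=1,\dots,b_r$ of a basis of $S_K/\mathfrak n$. For each generator $\xi$ and each $i$, there is a relation $\xi b_i-\sum_kc_kb_k\in\mathfrak n$. Modulo these relations, the span of the $b_i$ contains $1$ and is closed under the generators. Hence these at most $ndE$ relations generate $\mathfrak n$. It follows that

$$\dim\mathfrak n^i/\mathfrak n^{i+1}\le E\,(ndE)^i.$$

Summing over $i<m$ completes the proof. ∎

**Theorem 1 (Exchange of directions).** Let $I$ be an interval, $a\ge0$, $K=K_a$ and $\mathcal D=\mathcal D_I(P_a)$. Let $\mathfrak n\subseteq S_K$ be $C$-thin, and let $1\le j\le\mu$ satisfy

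$$\dim\mathcal D/\mathcal D[\mathfrak n^\mu]<2^j. \tag{8}$$

Then there is a $(C+jW^2)$-thin ideal $\mathfrak n'\subseteq S_{K_{a+jg}}$ such that

$$(\mathfrak n')^\mu\,U_I(P_{a+jg})=0.$$

*Proof.* Split $z_{a+1},\dots,z_{a+jg}$ into consecutive $g$-tuples $\zeta_1,\dots,\zeta_j$. Write

$$K^{(i)}=K(\zeta_1,\dots,\zeta_i),\qquad U_i=U_I(P_{a+ig}).$$

*Construction of the ideal.* By (4) and Lemma 1, $\dim U_i\le W$, and the algebra $\mathcal A_{K^{(i-1)}}(\zeta_i)$ maps $U_i$ into itself. The kernel $B_i$ of this action has codimension at most $W^2$. It also annihilates $U_j$, because $U_j$ lies in the derivative closure of $U_i$ and all operators commute.

Let $\Theta_i$ be the set of elements of $B_i\cap\mathfrak n$ that are polynomials in $\zeta_i$ with coefficients in $S_{K^{(i-1)}}$. By clearing denominators, $\Theta_i$ spans $B_i\cap\mathfrak n$. Let $\mathfrak n_i\subseteq S_{K^{(i-1)}}$ be the ideal generated by all these coefficients. Then $\mathfrak n_i\subseteq\mathfrak n$. Over $K^{(j)}$, define

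$$\mathfrak n'=\mathfrak n_1\cap\dots\cap\mathfrak n_j.$$

Take a new tuple $\zeta$. Let $B_i(\zeta)\subseteq\mathcal A_{K^{(j)}}(\zeta)$ be obtained from $B_i$ by renaming $\zeta_i$ as $\zeta$ and then extending scalars. We have $B_i(\zeta)\cap\mathfrak n\subseteq\mathfrak n_i$. So $\mathfrak n'$ contains

$$\mathfrak n\cap B_1(\zeta)\cap\dots\cap B_j(\zeta),$$

which has codimension at most $C+jW^2$ in $\mathcal A_{K^{(j)}}(\zeta)$. This proves thinness.

*Exchange.* Fix $N\in U_j$, an element $\eta\in\mathfrak n^{\mu-j}$ defined over $K$, and $\theta_i\in\Theta_i$ for $i=1,\dots,j$. Take new independent tuples $\zeta_1',\dots,\zeta_j'$. Let $\theta_i'$ be $\theta_i$ with $\zeta_i$ replaced by $\zeta_i'$, while $\zeta_1,\dots,\zeta_{i-1}$ are unchanged. We claim that

$$\tau N=0,\qquad\text{where }\tau=\eta\,\theta_1'\cdots\theta_j'\in\mathfrak n^\mu. \tag{9}$$

Suppose that $\tau N\ne0$. Introduce an independent $g$-tuple $\zeta^\gamma$ for every nonempty binary word $\gamma$ of length at most $j$, and let $\Omega$ be the field they generate over $K$. For $\beta\in\{0,1\}^j$, define a $K$-embedding $\sigma_\beta$ into $\Omega$ by

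$$\zeta_i\mapsto\zeta^{\beta_1\cdots\beta_{i-1}\beta_i},\qquad \zeta_i'\mapsto\zeta^{\beta_1\cdots\beta_{i-1}(1-\beta_i)}.$$

It acts coefficientwise on polynomials and operators. By Lemma 1(b), $N\in\mathcal D\otimes K^{(j)}$. Since $\mathcal D$ and $\mathfrak n$ are defined over $K$, we obtain

$$N_\beta:=\sigma_\beta(N)\in\mathcal D\otimes\Omega,\qquad \tau_\beta:=\sigma_\beta(\tau)\in\mathfrak n^\mu,\qquad \tau_\beta N_\beta\ne0.$$

If $\beta$ and $\gamma\in\{0,1\}^j$ first differ at position $i$, then $\sigma_\beta(\theta_i')=\sigma_\gamma(\theta_i)$. This factor of $\tau_\beta$ annihilates $N_\gamma$, because $\theta_iN=0$. Thus $\tau_\beta N_\gamma=0$ whenever $\beta\ne\gamma$.

Every $\tau_\beta$ annihilates $\mathcal D[\mathfrak n^\mu]$. Hence the $2^j$ vectors $N_\beta$ are independent modulo $\mathcal D[\mathfrak n^\mu]$. This contradicts (8) and proves (9).

*Comparison of coefficients.* The identity (9) is polynomial in the disjoint tuples $\zeta_1',\dots,\zeta_j'$, and $N$ involves none of them. Comparing coefficients gives

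$$\mathfrak n^{\mu-j}\,\mathfrak n_1\cdots\mathfrak n_j\,U_j=0.$$

Since $\mathfrak n'$ is contained in $\mathfrak n$ and in every $\mathfrak n_i$, the assertion follows. ∎

### 3.3 Construction of the hitting set

Each application of Theorem 1 increases the thinness parameter only additively. We can therefore apply it repeatedly, lowering the exponent of the annihilating ideal by one each time.

**Theorem 2 (Compression of derivative closures).** If $I$ is an interval and $\dim\mathcal D_I(P_a)\le\Delta^2$, then

$$\dim\mathcal D_I(P_{a+5h^3g})\le\Delta.$$

*Proof.* Put $M=4h^2+1$, so that $\Delta^2<2^M$. Apply Theorem 1 to the unit ideal with $j=\mu=M$. After $Mg$ steps of the chain, the current coefficient space $U$ satisfies $\mathfrak n^MU=0$ for an $MW^2$-thin ideal $\mathfrak n$.

Now suppose that $\mathfrak n^mU=0$, where $m>h$ and $\mathfrak n$ is $C$-thin with $C<2^g$. Let $\mathcal D$ be the derivative closure of $U$. The module $\mathcal D/\mathcal D[\mathfrak n^{m-1}]$ is annihilated by $\mathfrak n$ and generated by at most $W$ elements. By Lemma 2 and (6), its dimension is at most $WE<2^h$.

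Hence Theorem 1 applies with $j=h$ and $\mu=m-1$. After $hg$ further steps, we have the same situation with $m-1$ in place of $m$ and $C+hW^2$ in place of $C$.

We repeat this until $m=h$. The total number of $g$-tuples used is

$$M+(M-h)h\le5h^3.$$

So the thinness parameter never exceeds $5h^3W^2<2^g$, as required. At the end, the derivative closure is generated by at most $W$ elements and annihilated by $\mathfrak n^h$. By Lemma 2 and (6), its dimension is at most

$$W(2ndE)^h\le2^{h+h^2}\le\Delta.$$

By Lemma 1(b), any remaining steps do not increase it. ∎

**Theorem 3 (Hitting sets for orbits of ROABPs).** Let $\mathbb F$ be any field and

$$L=5\ell h^3g+2h^2=O(\ell^8).$$

Every nonzero polynomial (2) stays nonzero under the substitution (3). Consequently, let $\Gamma$ be any set of $n^2d+1$ elements of $\mathbb F$ or of an extension field. Then

$$\mathcal H=\Big\{\sum_{a=1}^Lt_a\,(1,z_a,\dots,z_a^{n-1})\ :\ t_a,z_a\in\Gamma\Big\}$$

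is a hitting set for the class (2), and $|\mathcal H|\le(n^2d+1)^{2L}$.

*Proof.* We show by induction on $k$ that

$$\dim\mathcal D_I(P_{5kh^3g})\le\Delta\qquad\text{for all intervals }I\text{ with }|I|\le2^k.$$

For $k=0$, the dimension is at most $d+1\le\Delta$. An interval of length at most $2^{k+1}$ is a disjoint union of at most two intervals of length at most $2^k$. By (5), its closure has dimension at most $\Delta^2$, and Theorem 2 completes the induction step. The same chain serves all intervals, since its directions are indeterminates.

Taking $k=\ell$ and $I=[n]$ gives $\dim S_{K_a}P_a\le2^{2h^2}$ for $a=5\ell h^3g$. We now show that each further step halves this dimension as long as the polynomial is nonconstant.

Suppose that $P_a$ is nonconstant. It cannot be invariant along $q(z_{a+1})$. Otherwise, renaming the indeterminate would make it invariant along a whole basis. Hence

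$$P_{a+1}=\varphi P_a,\qquad\varphi=\partial^{(e)}_{q(z_{a+1})},\qquad e\ge1.$$

By Lemma 1(c), $\varphi^2P_a=0$. So $\varphi$ has square zero on the derivative closure of $P_a$, and its image has at most half the dimension. That image is the derivative closure of $P_{a+1}$.

The closure of a nonconstant polynomial has dimension at least two. Thus $P_L$ is a nonzero constant, which solves Problem 1 and proves the first statement.

After the substitution (3), $f$ has degree at most $n^2d$ in each of its $2L$ variables. It is therefore nonzero somewhere on the grid $\Gamma^{2L}$. ∎

**Remark 1 (Role of invertibility).** The proof uses the matrix $A$ only to ensure that the directions $q(z)$ span the whole space. This assumption cannot be dropped. The determinant in Section 4.2 has a general branching program of polynomial size but vanishes under (3) for $L<m$. In particular, Theorem 3 does not extend to the closure of the orbits.

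## 4 Examples

We now apply the framework to two standard polynomial families. All statements in this section are exact, and no numerical experiments are involved.

### 4.1 Iterated matrix multiplication

Let $\mathrm{IMM}_{r,k}$ be the $(1,1)$ entry of a product of $k$ generic $r\times r$ matrices. It is multilinear and has an ROABP of width $2r$. The program reads each matrix entry by entry, keeping the old row vector while it accumulates the new one. Unused variables can be added as identity factors.

**Corollary 1 (Orbit of iterated matrix multiplication).** Over every field, the orbit of $\mathrm{IMM}_{r,k}$ in $n\ge r^2k$ variables has an explicit hitting set of size $2^{O(\log^9(2n))}$.

The bounds in [16, 5] are quasi-polynomial for this family only when $r$ is polylogarithmic.

### 4.2 Width of the determinant in arbitrary coordinates

**Corollary 2 (Coordinate-free lower bound).** Over every field, an ROABP computing any polynomial in the orbit of the $m\times m$ determinant in $m^2$ variables has width $2^{\Omega(m^{1/8})}$.

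*Proof.* If such an ROABP has width $w$, then the determinant itself has the form (2), with $n=m^2$ and $d=m$. Number the variables so that entry $(i,j)$ is $x_{i+m(j-1)}$. The substitution (3) gives the matrix

$$\Big(\sum_{a=1}^Lt_a\,z_a^{\,i-1}z_a^{\,m(j-1)}\Big)_{i,j},$$

which has rank at most $L$. Theorem 3 therefore forces $L\ge m$. Since $L=O(\log^8(2m^3w))$, the bound follows. ∎

### 4.3 Orbit of the determinant

The preceding example shows that the determinant needs other scaling vectors. Let $Y\subseteq\{\pm1\}^n$ be the support of a four-wise independent distribution of unbiased signs. There is an explicit such set with $|Y|=O(n^2)$; see [2]. The proof below combines the operator scaling of Gurvits [12] with the fourth moment method.

**Theorem 4 (Hitting sets for the orbit of the determinant).** Let $\operatorname{char}\mathbb F=0$, and let $X\colon\mathbb F^n\to\mathbb F^{m\times m}$ be a surjective affine map. Put $L'=\lfloor\log_{3/2}m\rfloor+1$. Then $\det X$ is nonzero at some point

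$$\sum_{a=1}^{L'}t_aq_a,\qquad q_a\in Y,\quad t_a\in\{0,\dots,m\}.$$

Hence the orbit of the determinant has an explicit hitting set of size $n^{O(\log(2m))}$.

*Proof.* The field generated by the coefficients of $X$ embeds in $\mathbb C$, so we may take $\mathbb F=\mathbb C$.

We first show that if $B_1,\dots,B_n$ span $\mathbb C^{r\times r}$, then $B(q)=\sum_iq_iB_i$ has rank at least $r/3$ for some $q\in Y$. Because the $B_i$ span, there is $c>0$ with

$$\sum_i\|GB_iH\|_F^2\ge c\,\|G\|_F^2\|H\|_F^2\qquad\text{for all }G,H.$$

So the left side attains its minimum on $\mathrm{SL}_r\times\mathrm{SL}_r$. Replace $B_i$ by $GB_iH$ for a minimizer. Stationarity along traceless Hermitian directions shows that $\sum_iB_iB_i^*$ and $\sum_iB_i^*B_i$ are scalar matrices. Their traces agree, so after rescaling both equal $I_r$.

For random $q$ and $B=B(q)$, we have $\mathbb E\operatorname{tr}BB^*=r$. Put $Z_{ij}=B_iB_j^*$, and note that $\sum_{i,j}\|Z_{ij}\|_F^2=r$. Four-wise independence gives

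$$\mathbb E\operatorname{tr}(BB^*)^2=r+\sum_{i\ne j}\big(\|Z_{ij}\|_F^2+\operatorname{tr}Z_{ij}^2\big)\le3r.$$

If $\rho$ is the largest rank of $B(q)$ on $Y$, then the Cauchy–Schwarz inequality yields $r\le\sqrt{3r\rho}$. Thus $\rho\ge r/3$.

Now let $X(p)$ have corank $r>0$, and choose bases in which $X(p)=\operatorname{diag}(I_{m-r},0)$. By surjectivity, the lower right blocks $B_i$ of the coefficient matrices of $X$ span $\mathbb C^{r\times r}$. Choose $q\in Y$ and a nonzero minor of $B(q)$ of order $\rho\ge r/3$.

Adjoining the first $m-r$ rows and columns gives a minor of $X(p+tq)$ whose coefficient of $t^\rho$ is nonzero. Its degree in $t$ is at most $m$. So $X(p+tq)$ has corank at most $2r/3$ for some $t\in\{0,\dots,m\}$. Starting from $p=0$, the corank is zero after $L'$ steps. ∎

## 5 Conclusions

We constructed hitting sets of quasi-polynomial size for the affine orbits of all ROABPs of polynomial width and degree, over every field. The construction is a single chain of tangential directions. Its analysis uses the small dimension of the coefficient spaces to exchange directions already used for independent ones, and this replaces the polynomial dependence on the width in the exponent by a polylogarithmic one. The results include the orbit of iterated matrix multiplication and a width lower bound in arbitrary coordinates. With other scaling vectors, a chain also hits the orbit of the determinant in characteristic zero.

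We did not optimize the exponent $8$, and for constant width the bounds in [16, 5] remain smaller. Polynomial-size hitting sets for these orbits are not obtained here. The orbit of the determinant in positive characteristic and sums of polynomials from different orbits are also left open.
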